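# New singularities in the noncollapsed degeneration of Einstein 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Noncollapsed limits of Einstein 4-manifolds were expected to have only the singularities met in Kähler geometry, and their curvature operator was expected to have a kernel at every singular point. We give counterexamples to both statements. We construct smooth Einstein metrics on arbitrarily large balls which converge to flat cones $\mathbb R^4/\Gamma$, for infinitely many groups $\Gamma$ that are not the group at infinity of any Kähler Ricci-flat ALE manifold. We also construct complete asymptotically hyperbolic Einstein manifolds converging to an orbifold whose curvature operator is invertible at its singular point. Finally, at a binary dihedral singularity of order 12, no Ricci-flat curvature tensor is obstructed. All of our bubbles are locally hyperkähler, but their orientations alternate, and the obstruction met by one bubble is cancelled by the next.

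## Introduction

Consider Einstein 4-manifolds,
$$\operatorname{Ric}(g_i)=\Lambda_i g_i,$$
with $\Lambda_i$ bounded, and points $x_i$ whose closed unit balls are compact and have volume bounded below. A subsequence of these balls converges in the Gromov–Hausdorff sense to an Einstein orbifold with isolated singularities $\mathbb R^4/\Gamma$ [And89, BKN89, Tia90, CN15]. Each singularity is produced by the shrinking of a finite tree of Ricci-flat ALE orbifolds [Ban90]. This theory leaves two basic questions open. Which groups $\Gamma$ occur? What does a singularity impose on the limit metric?

Both questions have had an expected answer. All known Ricci-flat ALE manifolds are Kähler, and Bando, Kasue and Nakajima conjectured that there are no others. The groups at infinity of the Kähler ones are classified [Kro89, Suv12, Wri12]. Up to conjugation in $O(4)$, they are the subgroups of $SU(2)$ and the cyclic groups $\frac1{dn^2}(1,dna-1)$. We say that these groups are *of class T*, as they define the T-singularities of algebraic geometry. They are the only groups which occur in limits of Kähler–Einstein surfaces.

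As for the metric, Biquard [Biq13] found that gluing an Eguchi–Hanson space at a singular point $p$ requires the curvature operator to satisfy
$$\det\mathbf R(p)=0 .$$
Ozuch [Ozu22] proved this condition for Gromov–Hausdorff limits of closed manifolds whose bubbles are Kähler and glued in a common orientation, and presented this situation as the conjecturally general one. Later work has added obstructions. There are higher order conditions [Ozu21], spherical and hyperbolic orbifolds are excluded [Ozu24, HO, Yao26], and limits with suitable Kähler bubbles are rigid [LO26]. To our knowledge, every known limit had singularities of class T and satisfied $\det \mathbf R=0$.

We show that the Einstein equation imposes neither of these properties.

### Singularities which are not of class T

For a positive integer $m\equiv1 \pmod 3$, let $\Gamma_m\subset U(2)$ be generated by
$$\begin{pmatrix}e^{i\pi/3}&0\\0&e^{-i\pi/3}\end{pmatrix}\qquad\text{and}\qquad e^{i\pi/2m}\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
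This is a nonabelian group of order $12m$ acting freely on $\mathbb S^3$. For $m>1$ it is not of class T in either orientation.

**Theorem 0.1.** *Let $m\equiv 1\pmod 3$ and $m>1$. There are a smooth 4-manifold $M$, Einstein metrics $g_i$ on $M$ with $\Lambda_i\to0$, and points $x_i$, such that the closed ball $\bar B_{g_i}(x_i,i)$ is compact and*
$$(M,g_i,x_i)\xrightarrow{\ GH\ }(\mathbb C^2/\Gamma_m,0).$$

The limit is a flat Kähler cone which cannot be a limit of smooth Kähler–Einstein surfaces. The theorem does not contradict the Bando–Kasue–Nakajima conjecture, since the only smooth bubbles involved are Eguchi–Hanson spaces. It shows that this conjecture, even if true, does not reduce the singularities of Einstein limits to the Kähler list.

### Failure of the obstruction $\det\mathbf R=0$

Our second result takes place in the complete, asymptotically hyperbolic setting where the obstruction was discovered.

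**Theorem 0.2.** *There is a sequence of complete, smooth, asymptotically hyperbolic Einstein metrics on a fixed 4-manifold, with converging conformal infinities, whose pointed Gromov–Hausdorff limit is an Einstein orbifold with one singular point $p$. The group at $p$ is the quaternion group of order 8, and*
$$\mathbf R^-(p)=-\operatorname{Id},\qquad \mathbf R^+(p)=\frac{3}{2^{5/3}-1}\operatorname{diag}\big(1,-2^{2/3},-2^{2/3}\big).$$
*In particular $\det\mathbf R(p)\ne0$. All the bubbles are hyperkähler.*

One might hope to replace $\det \mathbf R=0$ by some other condition on the curvature at $p$. For Ricci-flat limits there is no such condition in general.

**Theorem 0.3.** *Let $D_3\subset SU(2)$ be the binary dihedral group of order 12, and let $W$ be any $D_3$-invariant Weyl tensor on $\mathbb R^4$. There is a Ricci-flat orbifold with a singularity $\mathbb R^4/D_3$, whose curvature at that point is $W$, and which is a Gromov–Hausdorff limit of smooth compact Einstein manifolds with boundary.*

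Theorems 0.1 and 0.3 concern the local structure of limits, and their metrics are not claimed to be complete. We do not know whether these phenomena occur for closed manifolds of bounded diameter.

### Balancing bubbles of opposite orientations

A hyperkähler bubble placed at $p$ has an interaction energy $\langle\mathbf R^+(p),A\rangle$, where $A$ is the Gram matrix of its periods. The first obstruction is the derivative of this energy along the moduli of the bubble, and its vanishing forces $\det\mathbf R^+(p)=0$.

Now suppose that the bubble is an orbifold, and resolve its singular points by Eguchi–Hanson spaces of the *opposite* orientation. These interact with the nonzero half of the curvature of the first bubble. If the first bubble has size $\varepsilon$ and the deeper ones have size $\varepsilon^{3/2}$, the two energies are of the same order. Only their sum has to be critical. For quotients of Gibbons–Hawking spaces this sum is an explicit function, and it has critical points with $\det\mathbf R^+(p)\neq 0$.

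One of these configurations is a regular octahedron, and it is critical whenever $\mathbf R^+(p)$ is traceless and nonzero. It can therefore be inserted in a further Ricci-flat ALE orbifold whose group at infinity is $\Gamma_m$. This proves Theorem 0.1.

Resolving the equation modulo obstructions and identifying the obstruction with a curvature term are ideas of [Biq13, MV20, Ozu22]. The possibility that obstructions at different levels of a tree might compensate each other is mentioned in [Ozu22] as a difficulty. The interaction of oppositely oriented Eguchi–Hanson spaces was computed in [BK17], and the quotients we use appear in [Fos19]. The balanced configurations and their consequences are, as far as we know, new.

### Outline of the paper

In Section 1, we describe the spaces to be glued. In Section 2, we invert the linearized Einstein operator on each of them. In Section 3, we compute the interactions between consecutive levels of a tree. In Section 4, we prove that a transverse critical point of the total energy yields smooth Einstein metrics. In Section 5, we find such critical points and prove Theorems 0.2 and 0.3. In Section 6, we prove Theorem 0.1.

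## 1. Orbifolds, ALE spaces and their symmetries

### 1.1 Conventions

We write $SO(4)=Sp_+\cdot Sp_-$, where $Sp_\pm\cong SU(2)$ rotates $\Lambda^\pm$ and acts trivially on $\Lambda^\mp$. The curvature operator is the identity on the unit sphere. If $\operatorname{Ric}=\Lambda g$, it has two blocks $\mathbf R^\pm$, each of trace $\Lambda$. The sectional curvature of a plane is then the mean of the Rayleigh quotients of $\mathbf R^+$ and $\mathbf R^-$ at the two components of its bivector.

For symmetric 2-tensors we set
$$\hat h=h-\tfrac12(\operatorname{tr}h)g,\qquad Bh=\delta\hat h,\qquad (h,k)=\int\langle h,\hat k\rangle\,dv,\qquad P=\tfrac12\Delta_L-\Lambda .$$
Here $\delta=-\operatorname{div}$, its adjoint is $\delta^*$, and $\Delta_L$ is the Lichnerowicz Laplacian. We identify vector fields and 1-forms. The operator $P$ is formally symmetric for the pairing $(\cdot,\cdot)$, and
$$\operatorname{Ric}'(h)=\tfrac12\Delta_Lh-\delta^*Bh,\qquad 2B\delta^*=\nabla^*\nabla-\operatorname{Ric},\qquad (h,\delta^*Y)=\int\langle Bh,Y\rangle, \tag{1.1}$$
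the last identity being for compactly supported $Y$. On a Ricci-flat space, $\operatorname{Ric}'$ is also symmetric, $BP=\frac12\nabla^*\nabla B$, and $P\delta^*=\frac12\delta^*\nabla^*\nabla$.

On an Einstein space, $P$ acts on the trace as $\frac12\nabla^*\nabla-\Lambda$. On traceless tensors, identified with $\Lambda^+\otimes\Lambda^-$, we have the Weitzenböck formula
$$2P=\nabla^*\nabla-2\mathbf R^+-2\mathbf R^-+2\Lambda=\Delta_H-2\mathbf R^{\mp}, \tag{1.2}$$
where $\Delta_H$ is the Hodge Laplacian on $\Lambda^\mp$-valued 2-forms of type $\pm$.

We write $e$ for the flat metric and $r$ for the radius on a flat cone. Each of our spaces carries a positive function $\rho$, equal to $r$ in the charts at singular points and at ALE ends. We use the norms
$$\|h\|_{C^{k,\alpha}_\beta}=\sup\rho^\beta\Big(\sum_{j\le k}\rho^j|\nabla^jh|+\rho^{k+\alpha}[\nabla^kh]_\alpha\Big),$$
with a fixed $0<\alpha<1$. The notation $O(\rho^\gamma)$ includes the corresponding bounds on derivatives.

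### 1.2 The orbifolds to be desingularized

Let $n\in\{2,3\}$. Let $D_n\subset D_{2n}\subset Sp_-$ be the binary dihedral groups of orders $4n$ and $8n$, and let $Q\subset Sp_+$ be the quaternion group. Set
$$G=(Q\cdot D_{2n})/D_n\cong(\mathbb Z/2)^3 .$$

**Definition 1.1.** An Einstein orbifold $X$ is *symmetric* if it has a single singular point $p$, of type $\mathbb R^4/D_n$, and $G$ acts on $X$ by isometries which induce the standard action on the tangent cone at $p$.

The group $Q$ acts on $\Lambda^+$ by the diagonal rotations, so $\mathbf R^+(p)=\operatorname{diag}(R_1,R_2,R_3)$. We are free to relabel the three axes. We use two types of symmetric orbifolds.

**Type I.** $X$ is a compact connected domain with smooth nonempty boundary in a Ricci-flat orbifold, $p$ is an interior point, and the universal cover of $X\setminus\{p\}$ has connected boundary.

**Type II.** $X$ is the quotient by $D_2$ of Pedersen's metric on $\mathbb R^4$ [Ped86],
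$$\frac{dz^2}{U}+4\nu^2U\,\sigma_1^2+(z^2-\nu^2)(\sigma_2^2+\sigma_3^2),\qquad U=\frac{(z-\nu)\big(1+(z-\nu)(z+3\nu)\big)}{z+\nu},$$
where $z\ge\nu>0$ and $d\sigma_1=\sigma_2\wedge\sigma_3$ cyclically.

Pedersen's metric is complete, asymptotically hyperbolic and half conformally flat, with $\operatorname{Ric}=-3g$. It is invariant under $Sp_-$ and under the normalizer of a circle in $Sp_+$, so the quotient is symmetric. Set $s=1/4\nu^2$. The conformal infinity is $s^{-1}\sigma_1^2+\sigma_2^2+\sigma_3^2$. The curvature at the origin of the totally geodesic $(z,\sigma_1)$-plane is $-U''(\nu)/2=s-2$. Hence
$$\mathbf R^-\equiv-\operatorname{Id},\qquad\mathbf R^+(p)=\operatorname{diag}(2s-3,-s,-s). \tag{1.3}$$

### 1.3 Gibbons–Hawking orbifolds

Let $V=\frac12\sum_x m_x|\cdot-x|^{-1}$ on $\mathbb R^3$, with finitely many centers $x$ and positive integer multiplicities $m_x$. Take the circle bundle with a connection $\theta$ of period $2\pi$ such that $d\theta=*dV$, and add one point over each center. The metric and the 2-forms
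$$g=V^{-1}\theta^2+V|dx|^2,\qquad\omega_b=dx_b\wedge\theta+V*dx_b\quad(b=1,2,3)$$
define a hyperkähler ALE orbifold [GH78]. The isometries of $\mathbb R^3$ preserving $V$ lift to it, uniquely up to the circle action. The lifts of orientation-reversing isometries reverse $\theta$.

For a single center of multiplicity $k$, the space is $\mathbb R^4/\mathbb Z_k$, and the circle lies in $Sp_-$. The lifts are then the pairs $(q,u)$ with $q\in Sp_+$ and $u$ in the normalizer of the circle. Such a pair covers $\pm\operatorname{Ad}(q)$.

Suppose that the centers are symmetric under $x\mapsto-x$ and have total multiplicity $k$. Then $V=k/(2|x|)+O(|x|^{-3})$. Near infinity, identify the bundle with that of the flat model so that the difference of the connections decays and has no radial component. This gives a chart in which $g$ and the $\omega_b$ agree with the flat ones up to $O(r^{-4})$, and in which the lifts act as they do on the flat model.

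For a simple center $x$, let $V_x=\frac12|\cdot-x|^{-1}$ and $f=V_x/V$. The form
$$\sigma_x=d(f\theta)-*dV_x=df\wedge\theta-V*df$$
is smooth, closed, anti-self-dual and $O(r^{-4})$. Move $x$ with velocity $v$, so that $\dot V=-\partial_vV_x$ and $\dot\theta=-\iota_v*dV_x$, and let $Y$ be the horizontal lift of $fv$. Since $\iota_Y\omega_b=fv_b\theta+V_x\,\iota_v*dx_b$ and $dV_x\wedge*dx_b=dx_b\wedge*dV_x$, we obtain away from the centers
$$\dot\omega_b+\mathcal L_Y\omega_b=v_b\,\sigma_x. \tag{1.4}$$
On the sphere lying over an arc from a center $y$ to a center $y'$, the periods of $\omega_b$ and $\sigma_x$ are $2\pi(y'_b-y_b)$ and $2\pi(f(y')-f(y))$. Thus (1.4) also holds in cohomology.

For a hyperkähler ALE orbifold, we define the *period matrix*
$$A_{bc}=-[\omega_b]\cdot[\omega_c],$$
using $H^2\cong H^2_c$ with real coefficients. A variation $\dot\omega_b=\sigma_b$ by anti-self-dual forms induces a traceless variation of the metric. It is a universal nonzero multiple of $\sum_b\omega_b\circ\sigma_b$, and we denote it by $\mathbf o(\sigma)$.

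### 1.4 The two levels of bubbles

**The first level.** For $\ell=(\ell_1,\dots,\ell_n)\in\mathbb R_{>0}^n$, take the $2n$ simple centers $\pm\ell_ie_i$. An element of $D_n\setminus\mathbb Z_{2n}$ defines an involution $\iota$ of the Gibbons–Hawking manifold. It covers $x\mapsto-x$ and preserves the $\omega_b$. It reflects the fiber over $0$, so it has exactly two fixed points.

The quotient $(N,g_\ell)$ is a hyperkähler ALE orbifold asymptotic to $\mathbb R^4/D_n$, with two singular points $p_1,p_2$ of type $\mathbb R^4/\pm1$. The group $G$ acts on it. The nontrivial element of $D_{2n}/D_n$ is the half-turn of the circle, and it exchanges $p_1$ and $p_2$. The stabilizer $G_0$ of $p_1$ maps isomorphically onto the group of diagonal rotations of $\mathbb R^3$. At $p_j$ we use normal coordinates along the fiber and the three horizontal axes, in which $G_0$ acts diagonally.

**Lemma 1.2.** *The classes $[\omega_1],\dots,[\omega_n]$ form a basis of $H^2(N)$. The period matrix of $N$ is diagonal, with entries $4\pi^2\ell_i^2$ for $i\le n$ and $0$ otherwise. At both singular points, $\mathbf R^-=\operatorname{diag}(w_1,w_2,w_3)$, where*
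$$w_b(\ell)=\frac{\partial_b^2V(0)}{V(0)^2}=\frac1{V(0)^2}\sum_{i=1}^n\frac{3\delta_{ib}-1}{\ell_i^3}.$$

*Proof.* On the double cover, $H^2$ is the space of vectors $(v_x)$ indexed by the centers and having zero sum. The intersection form is $-\sum v_x^2$, and $[\omega_b]=(2\pi x_b)_x$. The involution acts by $(v_x)\mapsto(-v_{-x})$. This proves the first two statements.

The matrix $\mathbf R^-$ is diagonal by $G_0$-invariance. Since $dV(0)=0$, the Killing field $K$ generating the circle action has $\nabla K=0$ over $0$. The sectional curvature of the plane spanned by $K$ and the $b$-th horizontal direction is therefore
$$-\frac{\operatorname{Hess}(|K|^2/2)(V^{-1/2}e_b,V^{-1/2}e_b)}{|K|^2}=\frac{\partial_b^2V}{2V^2},$$
where we used $|K|^2=V^{-1}$. Since $\mathbf R^+=0$, this equals $\frac12w_b$. ∎

Let $\mathbf o_i$ be the variation of $g_\ell$ induced by $\dot\omega_i=\sigma_{\ell_ie_i}-\sigma_{-\ell_ie_i}$ and $\dot\omega_b=0$ for $b\ne i$. By (1.4), it induces the variation $\partial_{\ell_i}A$ of the period matrix. Near $p_j$, it differs from $\partial_{\ell_i}g_\ell$ by the Lie derivative of $g_\ell$ along a $G_0$-invariant vector field.

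**The second level.** Fix $b\in\{1,2,3\}$. Identify the tangent cone at $p_j$ with $\mathbb C^2/\pm1$ by means of the $b$-th *anti-self-dual* form. Let $(Z,g_\tau)$ be the Eguchi–Hanson metric on its minimal resolution. It is hyperkähler for the orientation opposite to that of $N$, and it is $G_0$-invariant. We normalize $\tau>0$ so that its period matrix is $\tau\,e_b\otimes e_b$. In the complex coordinates,
$$g_\tau=e+\tau T_b+O(r^{-8}), \tag{1.5}$$
where $T_b$ is homogeneous of degree $-4$.

Along this family the holomorphic volume form is fixed, so the variation of the Kähler form is closed and primitive of type $(1,1)$. Hence $\mathbf o_Z=\partial_\tau g_\tau=T_b+O(r^{-8})$ is of the form $\mathbf o(\sigma)$.

## 2. The linearized operator on the model spaces

### 2.1 The ALE spaces

**Lemma 2.1.** *On $N$ and on $Z$, the operator $P:C^{2,\alpha}_1\to C^{\alpha}_3$ is Fredholm, and its image is the annihilator of its kernel. The $G_0$-invariant part of the kernel has basis $\mathbf o_1,\dots,\mathbf o_n$ on $N$, and $\mathbf o_Z$ on $Z$. These tensors are $O(r^{-4})$ at infinity and satisfy $\operatorname{Ric}'(\mathbf o)=0$.*

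*Proof.* The flat Laplacian has no indicial root in $(-2,0)$, so the first statement follows from [LM85]. Elements of the kernel are smooth at the singular points and decay at infinity. By the maximum principle they satisfy $\operatorname{tr}h=0$ and $Bh=0$, so $\operatorname{Ric}'(h)=0$.

By (1.2), $h=\mathbf o(\sigma)$, where the $\sigma_b$ are decaying Hodge-harmonic forms, anti-self-dual for the hyperkähler orientation. The 1-forms $d^*\sigma_b$ are harmonic and decay, so they vanish by Bochner's formula. Thus the $\sigma_b$ are closed.

The expansion of $\sigma_b$ at infinity contains only even degrees, because $-1$ belongs to the group at infinity. A nonzero constant form multiplied by $r^{-2}$ is not closed. Hence $\sigma_b=O(r^{-4})$, and the space of such forms is isomorphic to $H^2$ [HHM04].

Finally, $G_0$ acts on the three parallel forms by three distinct characters. By Lemma 1.2, and by the analogous fact on $Z$, this identifies the invariant elements. ∎

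### 2.2 The outer orbifold

On a space with boundary, we impose only the gauge condition $Bh=0$ along the boundary. The following lemma is close to results of Anderson [And08].

**Lemma 2.2.** *If $X$ is of type I, then*
$$h\mapsto(Ph,\,Bh|_{\partial X}),\qquad C^{2,\alpha}(X)\to C^\alpha(X)\times C^{1,\alpha}(\partial X),$$
*has a bounded right inverse.*

*Proof.* Prescribing in addition the tangential part of $\hat h$ gives an elliptic boundary value problem. Indeed, on the half-space $\{y_0>0\}$, let $\hat h=Ce^{i\langle\xi,y\rangle-|\xi|y_0}$, where $C$ has no tangential part. The tangential components of $\delta\hat h=0$ give $C_{0a}=0$ for $a\neq0$, and the normal component then gives $C_{00}=0$. This problem is therefore Fredholm, and its cokernel is represented by smooth data [ADN64]. It suffices to prove that if a smooth tensor $k$ on $X$ and a smooth 1-form $\mu$ along $\partial X$ satisfy
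$$(Ph,k)+\int_{\partial X}\langle Bh,\mu\rangle=0\quad\text{for all }h,$$
then both vanish.

Let $X'$ be $X$ with an outer collar added. Extend $k$ by zero, and regard $\mu$ as a distribution supported on $\partial X$. Then $Pk+\delta^*\mu=0$ on $X'$. Applying $B$ shows that $Bk+\mu$ is harmonic. It vanishes on the collar, so $Bk+\mu=0$ by analyticity.

Solve $\frac12\nabla^*\nabla Y=\mu$ on $X'$ with Dirichlet boundary condition. The field $Y$ is continuous, and it is analytic off $\partial X$. The tensor $k_1=k+\delta^*Y$ satisfies $Pk_1=0$, so it is analytic. On the collar it equals $\delta^*Y$.

The equation $\delta^*Y_1=k_1$ prolongs to the equation for a parallel section of an analytic connection. As for Killing fields [Nom60], its local solutions therefore continue along all paths. We continue $Y$ from the collar. The preimage of the collar in the universal cover of $X'\setminus\{p\}$ is connected, so the continuation is single-valued. It also extends across $p$ in the local cover. We obtain an analytic field $Y_1$ on $X'$ with $\delta^*Y_1=k_1$, and $Y_1=Y$ on the collar.

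Now $\frac12\nabla^*\nabla Y_1=Bk_1=Bk+\mu=0$. Thus $Y-Y_1$ is harmonic inside $X$ and vanishes on $\partial X$, so $Y=Y_1$. It follows that $\mu=0$ and $k=0$. ∎

By averaging, we may take this right inverse to be $G$-equivariant. Given a background metric $\bar g$ and a constant $\Lambda$, we use the gauged Einstein operator
$$\mathbf\Phi(g)=\operatorname{Ric}(g)-\Lambda g+\delta_g^*\omega,\qquad\omega=B_{\bar g}\,g .$$
Its linearization at $\bar g$ is $P_{\bar g}$. If $\mathbf\Phi(g)=0$, the Bianchi identity gives
$$\nabla_g^*\nabla_g\,\omega=\operatorname{Ric}_g(\omega). \tag{2.1}$$

**Corollary 2.3.** *Let $(X,g_0)$ be of type I. For every smooth $G$-invariant metric $\bar g$ which is $C^{2,\alpha}$-close to $g_0$, and every small $\Lambda$, there is a $G$-invariant metric $\bar g+h$ with Einstein constant $\Lambda$. It depends smoothly on $(\bar g,\Lambda)$, and*
$$\|h\|_{C^{2,\alpha}}\le C\|\operatorname{Ric}(\bar g)-\Lambda\bar g\|_{C^\alpha}.$$

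*Proof.* By Lemma 2.2 and the implicit function theorem, we can solve $\mathbf\Phi(\bar g+h)=0$ with $\omega|_{\partial X}=0$. The Ricci curvature of the solution is small, so (2.1) and the Poincaré inequality give $\omega=0$. ∎

For $X$ of type II, we include in all norms an extra weight $e^{2d}$, where $d$ is the distance to $p$. Conditions on $\partial X$ are then omitted.

**Lemma 2.4.** *For $X$ of either type, $h\mapsto(Ph,Bh|_{\partial X})$ has a bounded equivariant right inverse from $C^\alpha_3\times C^{1,\alpha}(\partial X)$ to $C^{2,\alpha}_1$.*

*Proof.* On a small ball in the local cover at $p$, the Green operator maps $C^\alpha_3$ to $C^{2,\alpha}_1$. Subtracting a cutoff of this local solution reduces the problem to data which are regular at $p$. For type I, we then apply Lemma 2.2.

For type II, (1.2) and (1.3) give $P\ge1$ on $L^2$. On an asymptotically hyperbolic Einstein 4-manifold, if $P$ has no $L^2$ kernel, then it is an isomorphism between the Hölder spaces of weight $e^{\gamma d}$ for every $0<\gamma<3$ [Biq00, Lee06]. We apply this on $\mathbb R^4$ and restrict to invariant tensors. ∎

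## 3. Interactions between the levels of a tree

We fix two radial cutoff functions. The function $\chi_0$ equals 1 near $r=0$ and is supported in the charts at the singular points. The function $\chi_\infty$ equals 1 near infinity and is supported in the ALE charts. For a tensor $H$ on $\mathbb R^4$ with quadratic coefficients, $\mathbf R^\pm(H)$ denotes the curvature of $e+H$ at the origin.

### 3.1 The action of the outer curvature on a bubble

The next lemma is a form of the computations of [Biq13, MV20].

**Lemma 3.1.** *There is a universal constant $\kappa\ne0$ with the following property. Consider $N$ or $Z$ with its hyperkähler orientation, and let $H$ be a quadratic tensor on the asymptotic cone with $\operatorname{Ric}'_e(H)=\Lambda e$. For $\mathbf o=\mathbf o(\sigma)$ in the kernel of $P$, inducing the variation $\dot A$ of the period matrix,*
$$\big(\operatorname{Ric}'(\chi_\infty H)-\Lambda g,\ \mathbf o\big)=\kappa\,\langle\mathbf R^+(H),\dot A\rangle .$$

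*Proof.* The connection of $g$ on $\Lambda^+$ is trivial in the frame $(\omega_b)$. Its first variation in the direction $\chi_\infty H$ is given by three 1-forms $a_b$, which are linear in $\nabla(\chi_\infty H)$. We normalize them so that $da_b$ is the variation of $\mathbf R(\omega_b)$.

The anti-self-dual part of $da_b$ is then given by the traceless part of $\operatorname{Ric}'(\chi_\infty H)$. Since $\mathbf o$ is traceless, the left-hand side of the formula is a universal nonzero multiple of $\sum_b\int da_b\wedge\sigma_b$.

At infinity, $da_b=\sum_c\mathbf R^+_{bc}(H)\omega_c+O(r^{-4})$. The form $\beta_b=\sum_c\mathbf R^+_{bc}(H)\omega_c-da_b$ is therefore closed and $O(r^{-4})$. Since $\omega_c\wedge\sigma_b=0$,
$$\sum_b\int da_b\wedge\sigma_b=-\sum_b[\beta_b]\cdot[\sigma_b]=-\sum_{b,c}\mathbf R^+_{bc}(H)\,[\omega_c]\cdot[\sigma_b]=\tfrac12\langle\mathbf R^+(H),\dot A\rangle. \qquad\blacksquare$$

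### 3.2 The reaction of a deeper bubble

**Lemma 3.2.** *Let $u$ be a tensor on $N$ with $\operatorname{Ric}'(u)=0$ near the support of $\chi_0$. Suppose that $u=K+O(r^3)$ at $p_j$, with $K$ quadratic. Then*
$$\big(\operatorname{Ric}'(\chi_0T_b),\,u\big)=\kappa\,\mathbf R^-_{bb}(K).$$

*Proof.* On a Ricci-flat space, Green's formula reads
$$\int_U\langle\operatorname{Ric}'h,\hat k\rangle-\langle\hat h,\operatorname{Ric}'k\rangle=\int_{\partial U}\mathcal B(h,k).$$
Here $\mathcal B$ is antisymmetric and is a sum of terms $h*\nabla k$ and $\nabla h*k$. The flat flux $I=\int_{\{r=r_0\}}\mathcal B_e(K,T_b)$ does not depend on $r_0$, by homogeneity.

We have $\operatorname{Ric}'_e(K)=0$. Apply Green's formula on large balls of $Z$ to $\chi_\infty K$ and $\mathbf o_Z=T_b+O(r^{-8})$. This gives $(\operatorname{Ric}'(\chi_\infty K),\mathbf o_Z)=I$. By Lemma 3.1, applied with the reversed orientation, $I=\kappa\mathbf R^-_{bb}(K)$.

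On $N$, the integral to be computed converges, since its integrand is $O(r^{-2})$. By Green's formula outside a small ball, it equals
$$-\lim_{r_0\to0}\int_{\{r=r_0\}}\mathcal B(T_b,u)=I. \qquad\blacksquare$$

### 3.3 The total energy

Let $g_a$, for small $a\in\mathbb R$, be one of the following two families of symmetric Einstein metrics on $X$:

- in type I, the metric of Corollary 2.3 with $\bar g=g_0$ and $\Lambda_a=a$;
- in type II, Pedersen's metric with parameter $s=s_0+a$, and $\Lambda_a=-3$.

Let $R_i(a)$ be the eigenvalues of $\mathbf R^+_{g_a}(p)$. Choose axes $b_1,b_2\in\{1,2,3\}$ for the Eguchi–Hanson spaces at $p_1$ and $p_2$, and define
$$F_a(\ell,\tau)=4\pi^2\sum_{i=1}^nR_i(a)\,\ell_i^2+\sum_{j=1}^2\tau_j\,w_{b_j}(\ell). \tag{3.1}$$

If $b_1\ne b_2$, the variables $\tau_1,\tau_2>0$ are independent, and *invariant* will mean $G_0$-invariant. If $b_1=b_2$, we restrict to $\tau_1=\tau_2$, and *invariant* will mean $G$-invariant. In both cases, $\nabla F_a$ is the gradient in the independent variables among $(\ell,\tau)$, and $d$ is their number.

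**Definition 3.3.** A point $(\ell,\tau)$ is a *balanced configuration* if $\nabla F_0(\ell,\tau)=0$ and the map $(a,\ell,\tau)\mapsto\nabla F_a(\ell,\tau)$ is a submersion there.

## 4. Desingularization by balanced trees

**Theorem 4.1.** *Suppose that there is a balanced configuration. Then there are Einstein metrics $g^\varepsilon$ on a smooth manifold $M$, and parameters $a_\varepsilon\to0$, such that*
$$\operatorname{Ric}(g^\varepsilon)=\Lambda_{a_\varepsilon}g^\varepsilon,\qquad (M,g^\varepsilon)\xrightarrow[\varepsilon\to0]{\ GH\ }(X,g_0).$$
*The bubbles are $N$ and two Eguchi–Hanson spaces. In type I, $M$ is compact with boundary. In type II, the convergence is pointed, and $g^\varepsilon$ is complete and asymptotically hyperbolic, with the conformal infinity of $g_{a_\varepsilon}$.*

The rest of this section is the proof. The parameters $(a,\ell,\tau)$ range over a small ball of radius $\delta_0$ about the balanced configuration. By equivariant diffeomorphisms, we make the underlying spaces and all their charts independent of the parameters. All tensors are invariant, and all estimates are uniform in the parameters.

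### 4.1 The approximate metric

We work at the scale of $N$. Set $\eta=\varepsilon^{1/2}$, and glue
$$(X,\varepsilon^{-2}g_a),\qquad(N,g_\ell),\qquad(Z,\eta^2g_{\tau_1}),\qquad(Z,\eta^2g_{\tau_2}).$$
There is one outer neck, between the scales $(r_-,r_+)=(1,\varepsilon^{-1})$. There are two inner necks, between the scales $(r_-,r_+)=(\eta,1)$. On each neck we identify the normal coordinates of the larger piece $g_+$ with the ALE coordinates of the smaller piece $g_-$. Thus $g_+-e=O(r^2/r_+^2)$ and $g_--e=O(r_-^4/r^4)$. We set
$$\bar g=e+\chi_\infty(r/r_-)\,(g_+-e)+\chi_0(r/r_+)\,(g_--e) \tag{4.1}$$
on the necks, and we keep the given metrics elsewhere. This defines $(M,\bar g)$.

The function $\rho$ equals $r$ on the necks. On the four remaining pieces, it is comparable to $\varepsilon^{-1}$, $1$, $\eta$ and $\eta$.

Let $E=\operatorname{Ric}(\bar g)-\varepsilon^2\Lambda_a\bar g$. It vanishes on the outer piece. The key point is that $r_-^4/r_+^2=\varepsilon^2$ on every neck. The cross terms between $g_+-e$ and $g_--e$, the two cutoff errors, and the terms containing $\Lambda_a$ therefore all obey the same bound:
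$$E=O(\varepsilon^2\rho^{-4}),\qquad\text{and hence}\qquad\|E\|_{C^\alpha_3}\le C\varepsilon^{3/2}. \tag{4.2}$$

From now on, $\mathbf\Phi$ and $P$ are defined with the background $\bar g$ and the constant $\varepsilon^2\Lambda_a$.

### 4.2 Resolution modulo obstructions

On each bubble, at the balanced value of the parameters, choose smooth tensors which are dual to the basis of Lemma 2.1 for the pairing $(\cdot,\cdot)$. We take them compactly supported in the regular part. Transplant them to $M$ and normalize them in $C_3^\alpha$. If $b_1=b_2$, add the two Eguchi–Hanson tensors together. We obtain invariant tensors $f_1,\dots,f_d$.

**Proposition 4.2.** *For $\delta_0$ and $\varepsilon$ small, there are $h$ and $\lambda\in\mathbb R^d$, depending continuously on $(a,\ell,\tau)$, such that*
$$\mathbf\Phi(\bar g+h)=\sum_i\lambda_if_i,\qquad B_{\bar g}h|_{\partial M}=0,\qquad\|h\|_{C^{2,\alpha}_1}\le C\varepsilon^{3/2}.$$

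*Proof.* Consider the operator
$$(h,\lambda)\mapsto\Big(Ph-\sum\lambda_if_i,\ Bh|_{\partial M}\Big),\qquad C^{2,\alpha}_1\times\mathbb R^d\to C^\alpha_3\times C^{1,\alpha}_2(\partial M).$$
By Lemmas 2.1 and 2.4, its analogue on each model has a bounded right inverse $S_k$ at the balanced value of the parameters. These bounds are unchanged by rescaling the models.

Take a partition of unity $(\psi_k)$ indexed by the models, with transitions near $r=\sqrt{r_-r_+}$ on each neck. Take functions $\varphi_k$ equal to 1 on the support of $\psi_k$, which decrease to 0 over a quarter of each adjacent neck, measured in $\log r$. We may arrange that $\rho^j|\nabla^j\varphi_k|\le C/|\log\varepsilon|$ for $1\le j\le3$.

On the support of $\varphi_k$, our operator differs from the model operator by $O(\delta_0)+o(1)$ in operator norm. Hence $\sum_k\varphi_kS_k\psi_k$ is a right inverse up to an error of norm $O(\delta_0)+o(1)$. A Neumann series gives a uniformly bounded right inverse, continuous in the parameters.

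Write $\mathbf\Phi(\bar g+h)=E+Ph+\mathcal Q(h)$. The terms of $\mathcal Q$ have the forms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\operatorname{Rm}*h*h$. Since $\rho\ge c\eta$,
$$\|\mathcal Q(h)-\mathcal Q(h')\|_{C_3^\alpha}\le C\eta^{-1}(\|h\|+\|h'\|)\,\|h-h'\|$$
whenever $\eta^{-1}(\|h\|+\|h'\|)$ is small, the norms on the right being those of $C^{2,\alpha}_1$. By (4.2), $\eta^{-1}\|E\|\le C\varepsilon$. The contraction principle concludes the proof. ∎

In particular,
$$|h|\le C\varepsilon^{3/2}\rho^{-1}\le C\varepsilon,\qquad|\mathcal Q(h)|\le C\varepsilon^3\rho^{-4}. \tag{4.3}$$

### 4.3 Computation of the obstructions

We now extend the elements of the kernels to $M$.

**The Eguchi–Hanson spaces.** At $p_j$, rescale $\mathbf o_Z$ as a metric, so that its pointwise norm is unchanged, and cut it off by $\chi_0(r)$. The resulting tensor $\tilde{\mathbf o}$ is supported on the $j$-th Eguchi–Hanson piece and its neck. It satisfies
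$$|\tilde{\mathbf o}|+|P\tilde{\mathbf o}|\le C\varepsilon^2\rho^{-4}. \tag{4.4}$$

**The orbifold $N$.** A tensor $\mathbf o=\mathbf o_i$ need not vanish at the singular points. In the coordinates $y$ at $p_j$, we have $\mathbf o=c_j+O(r^2)$, where $c_j$ is a constant symmetric matrix.

On $Z$, the operator $\nabla^*\nabla:C^{2,\alpha}_1\to C^\alpha_3$ on vector fields is an isomorphism. Hence there is a unique harmonic vector field $Y_j=c_jy+O(r^{-1})$. The tensor $s_j=\delta^*Y_j$ satisfies $Ps_j=0$. After rescaling to $(Z,\eta^2g_{\tau_j})$, we have
$$Y_j=c_jy+O(\eta^2r^{-1}),\qquad s_j=c_j+O(\eta^2r^{-2}).$$
We define $\tilde{\mathbf o}=s_j$ on the Eguchi–Hanson pieces, and
$$\tilde{\mathbf o}=c_j+\chi_\infty(r/\eta)(\mathbf o-c_j)+\chi_0(r)(s_j-c_j)$$
on the inner necks. We keep $\mathbf o$ on the middle piece, and cut it off by $\chi_0(\varepsilon r)$ on the outer neck. Expanding as for (4.2), we find
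$$|\tilde{\mathbf o}|\le C\min(1,\rho^{-4}),\qquad |P\tilde{\mathbf o}|\le\begin{cases}C\varepsilon\rho^{-2}&\text{on the inner pieces and necks},\\ C\varepsilon^2\rho^{-4}&\text{elsewhere}.\end{cases} \tag{4.5}$$

We add the two Eguchi–Hanson tensors if $b_1=b_2$. This gives $\tilde{\mathbf o}_1,\dots,\tilde{\mathbf o}_d$, one for each variable of $F_a$. Set
$$\Psi_\varepsilon(a,\ell,\tau)=\varepsilon^{-2}\big((\mathbf\Phi(\bar g+h),\tilde{\mathbf o}_i)\big)_{1\le i\le d}.$$

**Proposition 4.3.** *As $\varepsilon\to0$, $\Psi_\varepsilon$ converges uniformly to $\kappa\nabla F_a(\ell,\tau)$. Moreover, for $\delta_0$ and $\varepsilon$ small, $\Psi_\varepsilon=0$ implies $\lambda=0$.*

*Proof.* By (4.3), (4.4) and (4.5), each of our tensors satisfies
$$|(Ph,\tilde{\mathbf o})|=|(h,P\tilde{\mathbf o})|\le C\varepsilon^{5/2},\qquad|(\mathcal Q(h),\tilde{\mathbf o})|\le C\varepsilon^3|\log\varepsilon| .$$
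It remains to find the limit of $\varepsilon^{-2}(E,\tilde{\mathbf o})$.

*The variable $\tau_j$.* Let $K_j$ be the quadratic part of $g_\ell$ at $p_j$. On compact subsets of $Z$,
$$\eta^{-2}\bar g=g_{\tau_j}+\eta^2\chi_\infty K_j+o(\eta^2).$$
Rescale the integral to $Z$, and recall that $\eta^4=\varepsilon^2$. By (4.2) and (4.4), the integrand is dominated by $C\rho^{-8}$. Lemmas 3.1 and 1.2 give
$$\varepsilon^{-2}(E,\tilde{\mathbf o})\longrightarrow\big(\operatorname{Ric}'(\chi_\infty K_j),\mathbf o_Z\big)=\kappa\,w_{b_j}(\ell).$$
This is $\kappa\,\partial_{\tau_j}F_a$. If $b_1=b_2$, we sum over $j$.

*The variable $\ell_i$.* Let $H_a$ be the quadratic part of $g_a$ at $p$. On compact subsets of the regular part of $N$, $\varepsilon^{-2}E$ converges to $E_\infty+E_0$, where
$$E_\infty=\operatorname{Ric}'(\chi_\infty H_a)-\Lambda_ag_\ell,\qquad E_0=\sum_j\tau_j\operatorname{Ric}'(\chi_0T_{b_j}).$$
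The bound (4.2) is not integrable at the singular points, so we first change gauge. Let $\tilde Y=\sum_j\chi_0Y_j$ on $M$ and $Y=\sum_j\chi_0\,c_jy$ on $N$, and set
$$\tilde u=\tilde{\mathbf o}_i-\delta^*_{\bar g}\tilde Y,\qquad u=\mathbf o_i-\delta^*_{g_\ell}Y .$$
The Bianchi identity $B_{\bar g}E=0$ gives $(E,\tilde{\mathbf o}_i)=(E,\tilde u)$.

The tensor $\tilde u$ vanishes on the Eguchi–Hanson pieces. On the part of an inner neck where $\chi_0=1$, formula (4.1) gives
$$\tilde u=\chi_\infty(r/\eta)(\mathbf o_i-c_j)-\tfrac12\mathcal L_{Y_j}\big(\chi_\infty(r/\eta)(g_\ell-e)\big).$$
Thus $|\tilde u|\le C\min(\rho^2,\rho^{-4})$, and $\tilde u\to u$ locally uniformly. By dominated convergence,
$$\varepsilon^{-2}(E,\tilde{\mathbf o}_i)\longrightarrow(E_\infty,u)+(E_0,u).$$

Since $BE_\infty=0$ and $Y$ has compact support, Lemma 3.1 gives
$$(E_\infty,u)=(E_\infty,\mathbf o_i)=\kappa\,\partial_{\ell_i}\Big(4\pi^2\sum_kR_k(a)\ell_k^2\Big).$$

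For the second term, $\operatorname{Ric}'(u)=0$ and $u=K+O(r^3)$ at $p_j$, with $K$ quadratic. Hence $\mathbf R^-(K)$ is the variation of $\mathbf R^-(p_j)$ in the direction $u$. Near $p_j$, the tensor $u$ differs from $\partial_{\ell_i}g_\ell$ by the Lie derivative along an invariant vector field. Such a term does not change the eigenvalues of $\mathbf R^-(p_j)$ on the three $G_0$-invariant lines. So $\mathbf R^-_{bb}(K)=\partial_{\ell_i}w_b$, and Lemma 3.2 gives
$$(E_0,u)=\kappa\sum_j\tau_j\,\partial_{\ell_i}w_{b_j}.$$
The sum of the two terms is $\kappa\,\partial_{\ell_i}F_a$.

*The multipliers.* Rescale each $f_k$ by a constant so that its $L^1$ norm is of order one and it remains dual to the kernel on its own bubble. The matrix $(f_k,\tilde{\mathbf o}_i)$ then has two diagonal blocks, one for each level, which are $\operatorname{Id}+O(\delta_0)+o(1)$.

The pairings of the $f_k$ of $N$ with the Eguchi–Hanson tensors tend to zero by (4.4). The other off-diagonal pairings are bounded by (4.5). The matrix is therefore invertible, and $\Psi_\varepsilon=0$ forces $\lambda=0$. ∎

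### 4.4 End of the proof of Theorem 4.1

By Definition 3.3, there is a $d$-dimensional slice through the balanced configuration on which $\nabla F$ is a diffeomorphism onto a neighborhood of $0$. The map $\Psi_\varepsilon$ is continuous and converges uniformly to $\kappa\nabla F$. By Brouwer's theorem, it has a zero on the slice, which tends to the balanced configuration as $\varepsilon\to0$. At this zero, $g=\bar g+h$ solves $\mathbf\Phi(g)=0$, and it is smooth in the interior by elliptic regularity. It remains to prove that $\omega=B_{\bar g}g$ vanishes.

In type II, $\omega$ tends to zero at infinity. By (2.1) and the equation $\operatorname{Ric}_g=-3\varepsilon^2g-\delta_g^*\omega$,
$$\tfrac12\operatorname{div}\nabla|\omega|^2-\tfrac12\,\omega\big(|\omega|^2\big)=|\nabla\omega|^2+3\varepsilon^2|\omega|^2 .$$
The maximum principle gives $\omega=0$. We learned this form of the argument from [FLW11].

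In type I, functions vanishing on $\partial M$ satisfy a Hardy inequality
$$\int\rho^{-2}f^2\le C\int|\nabla f|^2$$
with $C$ independent of $\varepsilon$. To see this, start with the Poincaré inequality on the outer piece. Then move inward, using on each neck the radial inequality
$$r_1^2f(r_1)^2+\int_{r_1}^{r_2}rf^2\,dr\le r_2^2f(r_2)^2+\int_{r_1}^{r_2}r^3(f')^2\,dr,$$
and on each bubble the Poincaré inequality with a boundary term. All these inequalities are scale invariant.

Since $\Lambda_a=a$, the equation $\mathbf\Phi(g)=0$ and Proposition 4.2 give $\rho^2|\operatorname{Ric}_g|\le C(\delta_0+\varepsilon)$. By (2.1) and Hardy's inequality applied to $|\omega|$,
$$\int|\nabla\omega|^2\le C(\delta_0+\varepsilon)\int|\nabla\omega|^2 .$$
Thus $\omega=0$ in this case as well.

The metric $g^\varepsilon=\varepsilon^2g$ is therefore Einstein. By (4.3), it is $(1+C\varepsilon)$-bi-Lipschitz to $\varepsilon^2\bar g$. This gives the convergence and identifies the bubbles. In type II, $h=O(e^{-2d})$ at infinity, which gives the last statement. ∎

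## 5. Balanced configurations

### 5.1 The equations

Introduce the variables $t_j=\tau_j/(4\pi^2V(0)^2)$, and set
$$q_i=\sum_{j=1}^2t_j\,(3\delta_{ib_j}-1).$$
This change of variables does not affect Definition 3.3, and
$$\frac{F_a}{4\pi^2}=\sum_{i=1}^n\big(R_i(a)\,\ell_i^2+q_i\,\ell_i^{-3}\big).$$
The critical points are the solutions of
$$2R_i\ell_i^5=3q_i\quad(1\le i\le n),\qquad\quad 3\ell_{b_j}^{-3}=\sum_{i=1}^n\ell_i^{-3}\quad(j=1,2). \tag{5.1}$$

The function $F_a$ is homogeneous of degree 2 under $(\ell,t)\mapsto(c\ell,c^5t)$. At a critical point, the vector $v=(\ell,5t)$ therefore lies in the kernel of the Hessian. Since $dF_a(v)=2F_a$, we obtain the following criterion.

**Lemma 5.1.** *A solution of (5.1) is balanced if the kernel of the Hessian is spanned by $v$ and $\sum_{i\le n}R_i'(0)\,\ell_i^2\ne0$.*

### 5.2 A complete example with invertible curvature

*Proof of Theorem 0.2.* Take $X$ of type II, so that $n=2$, and take $b_1=b_2=1$ and $t_1=t_2=t$. Then $(q_1,q_2)=(4t,-2t)$, and (5.1) becomes
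$$\ell_1=2^{1/3}\ell_2,\qquad R_1\ell_1^5=6t,\qquad R_2\ell_2^5=-3t .$$
This system has a solution with $t>0$ exactly when $R_1>0$ and $R_2=-2^{2/3}R_1$. By (1.3), this happens for
$$s_0=\frac{3\cdot2^{2/3}}{2^{5/3}-1},\qquad\text{where}\qquad R_1=2s_0-3=\frac3{2^{5/3}-1}.$$

The linearization of the first equation makes $\dot\ell$ proportional to $\ell$, and the second equation then determines $\dot t$. So the kernel of the Hessian is spanned by $v$. Moreover,
$$R_1'\ell_1^2+R_2'\ell_2^2=(2^{5/3}-1)\,\ell_2^2\ne0 .$$
The configuration is balanced, and Theorem 4.1 applies. The curvature of the limit is given by (1.3). ∎

### 5.3 The octahedron

For $n=3$ and $\ell_1=\ell_2=\ell_3$, the centers are the vertices of a regular octahedron. Then $w_1=w_2=w_3=0$, so Eguchi–Hanson spaces can be inserted along any axis and at any scale. This freedom is enough to balance every nonzero traceless $\mathbf R^+$.

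**Theorem 5.2.** *Every symmetric Ricci-flat orbifold of type I with a singularity $\mathbb R^4/D_3$ and $\mathbf R^+(p)\neq0$ is a Gromov–Hausdorff limit of smooth compact Einstein manifolds with boundary, whose Einstein constants tend to zero.*

*Proof.* Label the axes so that $R_1\ge R_2\ge R_3$. We have $\sum R_i=0$. Take $\ell=(1,1,1)$. Then the second group of equations in (5.1) holds. Since $\sum_iR_i(a)=a$, we also have $\sum R_i'(0)\ell_i^2=1$.

Suppose first that $R_2>R_3$, and take $(b_1,b_2)=(1,2)$. Then $q=(2t_1-t_2,\ 2t_2-t_1,\ -t_1-t_2)$, and the remaining equations are solved by
$$t_j=\tfrac29(R_j-R_3)>0,\qquad j=1,2.$$
The linearization of the second group of equations gives $\dot\ell_1=\dot\ell_2=\dot\ell_3$. The first group then determines $\dot t$. So the kernel of the Hessian is spanned by $v$.

Suppose now that $R_2=R_3$. Then $(R_1,R_2,R_3)=(2c,-c,-c)$ with $c>0$. Take $b_1=b_2=1$ and $t_1=t_2=t$. Then $q=(4t,-2t,-2t)$, and $t=c/3$ is a solution. Since no $R_i$ vanishes, the linearization of the first group of equations gives $5\dot\ell_i=\dot t/t$ for all $i$. Again the kernel is spanned by $v$.

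In both cases, Lemma 5.1 and Theorem 4.1 apply. ∎

*Proof of Theorem 0.3.* After a rotation by an element of $Sp_+$, the tensor $W^+$ is diagonal. The tensor $W^-$ is invariant under a rotation of order 3, hence under all rotations about the same axis. So $W$ belongs to the space $\mathcal W$ of Weyl tensors invariant under $Q\cdot D_6$.

For $W'\in\mathcal W$, let $H_{W'}$ be the quadratic term of a metric with curvature $W'$ in normal coordinates. On the unit ball of $\mathbb R^4/D_3$, which is of type I, the metric $e+\varsigma H_{W'}$ has Ricci curvature $O(\varsigma^2)$. Corollary 2.3 corrects it to a symmetric Ricci-flat metric. The curvature of this metric at $p$ is $\varsigma W'+O(\varsigma^2)$, and it depends smoothly on $(\varsigma,W')$.

Fix a small $\varsigma>0$ and multiply these metrics by $\varsigma$. By the inverse function theorem, we obtain a continuous family of symmetric Ricci-flat metrics, parametrized by their curvature at $p$, which ranges over a neighborhood of $W$ in $\mathcal W$. On a slightly smaller ball, they are of type I.

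Those with $\mathbf R^+(p)\ne0$ are limits of smooth Einstein manifolds by Theorem 5.2. They are dense in the family, so a diagonal argument covers the others. ∎

## 6. Singularities which are not of class T

We now place the octahedron inside a third bubble, whose orientation is again reversed.

### 6.1 A locally hyperkähler orbifold asymptotic to $\mathbb C^2/\Gamma_m$

Write $m=1+3k$ with $k\ge1$. Let $\tilde Y$ be the Gibbons–Hawking orbifold with a center of multiplicity 2 at the origin and with $6k$ simple centers
$$\big(j\cos\phi,\ j\sin\phi,\ 0\big),\qquad 1\le j\le k,\qquad \phi\in\tfrac\pi6+\tfrac\pi3\mathbb Z .$$
The total multiplicity is $2m$. We orient $\tilde Y$ so that its parallel forms are *anti*-self-dual. On the tangent cone $\mathbb R^4/\pm1$ at the origin, the circle then lies in $Sp_+$, and $Sp_-$ covers the rotations of $\mathbb R^3$.

The centers are invariant under $x\mapsto-x$ and under the dihedral rotation group of order 12. Hence $(Q\cdot D_6)/\pm1$ acts on $\tilde Y$ by isometries, with the standard action on the tangent cone at the origin. We choose $D_3\subset D_6$ so that its half-turns have their axes in the directions $\phi\in\frac\pi3\mathbb Z$. The rotation axes of $D_3$ then contain no simple center. Let
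$$Y_m=\tilde Y\big/(D_3/\pm1).$$

**Proposition 6.1.** *The space $Y_m$ is a symmetric Ricci-flat ALE orbifold, asymptotic to $\mathbb C^2/\Gamma_m$. Its only singular point $p$ is of type $\mathbb R^4/D_3$, and*
$$\mathbf R^+(p)=\operatorname{diag}(2c,-c,-c)\quad\text{with }c>0.$$
*For large $L$, the domain $\{|x|\le L\}\subset Y_m$ is of type I.*

*Proof.* Let $u\in D_3\setminus\{\pm1\}$ cover a rotation of angle $\psi$. Its fixed points lie over the axis of this rotation. Since $u$ preserves $\theta$, it rotates the fibers over each open half-axis by a constant angle.

On the flat model $\mathbb C^2/\mathbb Z_{2\mu}$, an element of $SU(2)$ with eigenvalues $e^{\pm i\psi/2}$ rotates these fibers by $\pm\mu\psi$. At the origin we have $\mu=1$, so the angle is $\pm\psi\notin2\pi\mathbb Z$. Thus $D_3/\pm1$ acts freely away from the origin, and also on the link at infinity.

At infinity we have $\mu=m$. Since $m\equiv1\pmod 3$, a rotation of order 3 acts there through the same element of $SU(2)$ as at the origin. A half-turn $u$ acts as $e^{i\pi(1-m)/2m}u$, which has eigenvalues $\pm e^{i\pi/2m}$. Its square generates $\mathbb Z_{2m}$. After conjugation by a diagonal matrix, these elements are the generators of $\Gamma_m$.

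Near the origin, $V=|x|^{-1}+c+O(|x|^2)$ with $c>0$. The surface over the vertical half-axis is fixed by a lift of a rotation, so it is totally geodesic. Its metric is $V\,dx_3^2+V^{-1}\theta^2$. In terms of the distance $r$ to the origin,
$$V^{-1/2}=\frac r2\Big(1-\frac c6r^2+O(r^4)\Big),$$
so its Gauss curvature at the origin is $c$. Since $\mathbf R^-=0$, the eigenvalue of $\mathbf R^+$ on the axis of the circle is $2c$. Invariance under the circle and the vanishing of the trace give the other two eigenvalues.

Finally, the set $\{0<|x|\le L\}\subset\tilde Y$ is simply connected, because the fiber bounds a disc at any simple center. Its boundary is connected. It is the universal cover of the punctured domain in $Y_m$, which is therefore of type I. ∎

### 6.2 Proof of Theorem 0.1

The group $\Gamma_m$ is not abelian. It acts nontrivially on $\Lambda^-$. It also contains the scalar $e^{i\pi/m}$, which acts nontrivially on $\Lambda^+$ when $m>1$. It is therefore not of class T in either orientation.

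The rescaled orbifolds $(Y_m,i^{-2}g,p)$ converge to $(\mathbb C^2/\Gamma_m,0)$. Choose $L_i$ so large that the domain $X_i=\{|x|\le L_i\}$ contains the ball of radius $i+1$ about $p$ for the metric $i^{-2}g$. By Proposition 6.1 and Theorem 5.2, $X_i$ is a limit of smooth Einstein manifolds with boundary, whose Einstein constants tend to zero.

For each $i$, take one of these manifolds and rescale it by $i^{-2}$. We choose it far enough in the sequence that its Einstein constant is at most $1/i$ in absolute value and that it is $1/i$-close to $(X_i,i^{-2}g)$. By the construction of Section 4, we may also assume that its boundary is at distance greater than $i$ from a point $x_i$ of the bubble region.

The interiors of these manifolds are all diffeomorphic. They converge to $\mathbb C^2/\Gamma_m$ in the pointed Gromov–Hausdorff sense. ∎

The bubble tree of this sequence has three levels: the orbifold $Y_m$, the octahedral orbifold $N$, and two Eguchi–Hanson spaces. Each of them is half conformally flat, and the vanishing half of the curvature changes at each level.

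All the new singularities constructed here have noncyclic groups, and we end with the two cases which our method does not reach.

**Question.** Can a cyclic group which is not of class T occur in a noncollapsed limit of Einstein 4-manifolds? Can any of the degenerations above occur for closed manifolds of bounded diameter?
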